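\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\n}{{\mathfrak{n}}}
\newcommand{\g}{{\mathfrak{g}}}
\newcommand{\h}{{\mathfrak{h}}}
\newcommand{\ad}{\operatorname{ad}}
\begin{document}
\title[Perfect parking]{Perfect parking of cars and flying saucers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C15, 58A30, 51E24, 51H20, 93B27}

\begin{abstract}
A machine with two controls is a pair of line fields on an $m$-dimensional
manifold. It always has arbitrarily small closed circuits with at most $2m$
legs and we call it `perfect' if it has none with fewer. We prove that, near a
regular point, a smooth machine is perfect if and only if it is modelled on the
full flag manifold of a split semisimple group of rank two. In particular $m$
is $2$, $3$, $4$, or~$6$. This is a Feit--Higman theorem for germs, with no
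hypothesis of symmetry, compactness, or algebraicity. The perfect machines with
$m=6$ are exactly the $(2,3,5)$ distributions, and a flying saucer in $G_2$
mode can be made perfect exactly when its $G_2$ contact structure is flat. With
three or more controls we obtain a local form of Tits' classification of
spherical buildings.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}
In all that follows $F$ will be a smooth manifold of dimension $m\geq2$,
regarded as the configuration space of a {\em machine\/} with two controls. By
this we mean a pair of line fields on~$F$, spanned locally by pointwise
independent vector fields $X$ and~$Y$. The controls are used one at a time. An
{\em itinerary\/} is a path made from finitely many non-trivial arcs, its {\em
legs}, which are alternately tangent to $X$ and~$Y$. A {\em circuit\/} is an
itinerary that finishes where it began. A car, which one may steer or drive, is
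a machine with $m=4$, as in~\cite{HiN}. The flying saucer of Eastwood and
Nurowski~\cite{EN}, flown in its $G_2$ mode, is a machine with $m=6$. Five
co\"ordinates give its position and attitude, and the sixth is a joystick
selecting a direction of flight from a twisted cubic.

The Chow--Rashevskii Theorem says that such machines can be parked anywhere. We
ask how economically this can be done. Each leg supplies one parameter, so $m$
legs are needed to reach an open set. The machine is {\em perfect\/} if none of
this freedom is wasted, meaning that a small itinerary with $m$ legs is
determined by its endpoints and the control with which it starts.

In~\cite{EN} the twisted cubic, and with it the group~$G_2$, is imposed on the
saucer from outside. We shall see that $G_2$ is instead forced by economy of
parking. On an open dense set, the only perfect machines are
\begin{itemize}
\item pairs of transverse foliations of a surface ($m=2$),
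\item second order ordinary differential equations ($m=3$),
\item third order ordinary differential equations ($m=4$),
\item $(2,3,5)$ distributions with their abnormal curves ($m=6$),
\end{itemize}
and all of these, flat or curved, are perfect. They are the geometries modelled
on $G/B$, where $B$ is a Borel subgroup and $G$ is split of type
$A_1\times A_1$, $A_2$, $B_2$, or~$G_2$.

Perfection is a local version of the girth axiom for the generalised $m$-gons
of Tits~\cite{T1}. Feit and Higman~\cite{FH} showed that finite thick
generalised $m$-gons have $m\in\{2,3,4,6,8\}$. Knarr~\cite{Kn} showed that
compact connected ones of finite dimension have $m\in\{3,4,6\}$. Flag varieties
are characterised among Fano manifolds by their ${\mathbb{P}}_1$-fibrations
in~\cite{OSWW}. These arguments are global, resting on eigenvalue
multiplicities, cohomology rings, and intersection numbers, none of which is
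available for a germ. Non-compact incidence geometries of this kind are
axiomatised by Rosehr~\cite{R}. We know of no earlier restriction on $m$ for
smooth germs. Our treatment is confined to one-dimensional controls and we make
no claim about foliations with leaves of higher dimension.

Section~\ref{girth} sets up the problem. The classification is stated in
Section~\ref{perfect}, where an argument from optimal control shows that there
are no other perfect machines. Section~\ref{pentagons} proves the converse by
counting the solutions of the equations for a circuit. In
Section~\ref{saucer} we return to the saucer and interpret its harmonic
curvature. Section~\ref{buildings} allows more controls, and there the flag
manifolds of $F_4$, $E_6$, $E_7$, and $E_8$ appear for the same reason. An
appendix collects what we need about multiplicities of smooth maps.

\section{The girth of a machine}\label{girth}
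We write $x\cdot X(t)$ for the flow of $X$ and compose flows from left to
right. A {\em word\/} is an alternating expression such as
$X(t_1)Y(t_2)X(t_3)\cdots$ with real {\em times\/}~$t_i$. It represents an
element of the free product $\R*\R$. By deleting letters whose time is zero and
amalgamating their neighbours, any word reduces to an itinerary or to the empty
word, in which case we call it {\em trivial}. A trivial word has some time
equal to zero. By induction, the trivial words with given letters form a finite
union of linear subspaces in the space of times. In particular, non-triviality
is an open condition.

The {\em girth\/} at $x\in F$ is the least $r$ such that every neighbourhood of
$x$ contains a circuit with $r$ legs.

\begin{thm}\label{moore}
The girth at $x$ is even and at most~$2m$. It is at least $2k$ if and only if,
sufficiently near~$x$, an itinerary with $k$ legs is determined by its first
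letter and its two endpoints.
\end{thm}
\begin{proof}
If a circuit has an odd number of legs, we may move its starting point and
amalgamate the first leg with the last. A single short leg cannot close up, so
repeating this leads to a circuit with an even number of legs.

Suppose two different itineraries with $k$ legs have the same first letter and
the same endpoints. Going out along one and back along the other is a
non-trivial word, which reduces to a circuit with fewer than $2k$ legs.
Conversely, take a circuit with times $t_1,\dots,t_{2j}$, where $j<k$. For
small generic $a$ and~$b$, the times
$$(a,t_2,\dots,t_j,b)\quad\mbox{and}\quad
(a-t_1,-t_{2j},\dots,-t_{j+2},b-t_{j+1})$$
give two itineraries with the same letters and the same endpoints, provided we
start at the appropriate point on the leaf containing the first leg. We may
append common legs until there are~$k$. Finally, an open subset of $\R^{m+1}$
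has no continuous injection into~$F$, so the girth is less than $2m+2$.
\end{proof}

Thus, a machine is {\em perfect at $x$\/} when its girth at $x$ is~$2m$. This
is an open condition on~$x$. Applying invariance of domain to the last $m$
legs, we obtain the following consequence of perfection.
\begin{equation}\label{open}
\parbox{.82\textwidth}{If a small itinerary has at least $m$ legs, then varying
its times moves its final point throughout a neighbourhood.}
\end{equation}

Let $D^k\subset TF$ be the span of all brackets of $X$ and $Y$ of length at
most~$k$. A point is {\em regular\/} if the ranks of the $D^k$ are constant
near it. The regular points are open and dense. If the $D^k$ fail to exhaust
$TF$ near a regular point, then the machine is tangent to a foliation of
smaller dimension and, by Theorem~\ref{moore}, is not perfect. So suppose they
exhaust~$TF$. The {\em symbol\/} at~$x$ is
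$$\textstyle\n=\bigoplus_k\n_k,\qquad\n_k=D^k_x/D^{k-1}_x.$$
It is a graded nilpotent Lie algebra of dimension~$m$, generated by the classes
of $X$ and~$Y$. Let $N$ be the corresponding simply-connected group and
$\delta_\epsilon$ its dilations. We shall use the standard nilpotent
approximation~\cite{B,J}. It provides {\em privileged co\"ordinates}, depending
smoothly on~$x$, that identify a neighbourhood of $x$ with a neighbourhood of
$1\in N$ in such a way that
\begin{equation}\label{rescale}
X_\epsilon=\epsilon(\delta_\epsilon^{-1})_*X\quad\mbox{and}\quad
Y_\epsilon=\epsilon(\delta_\epsilon^{-1})_*Y
\end{equation}
extend smoothly across $\epsilon=0$, where they are the left-invariant
generators of~$\n$. An itinerary of bounded size for $(X_\epsilon,Y_\epsilon)$
is a small itinerary for $(X,Y)$.

\section{The perfect machines}\label{perfect}
Put $y_i=(\ad X)^iY$. We say that a machine is {\em of standard type\/} on an
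open set if, possibly after interchanging $X$ and~$Y$, it satisfies one line of
the following table there.
$$\begin{array}{c|c|l|l}
G&m&\mbox{frame for }TF&\mbox{further conditions}\\ \hline
A_1\times A_1&2&X,y_0&\\
A_2&3&X,y_0,y_1&\\
B_2&4&X,y_0,y_1,y_2&[Y,y_1]\in D^2\\
G_2&6&X,y_0,y_1,y_2,y_3,[Y,y_3]&[Y,y_1]\in D^2,\enskip y_4\in D^4
\end{array}$$
These are the Serre relations. They say that the symbol is everywhere the
nilradical of a Borel subalgebra, with $X$ and $Y$ as simple root vectors. For
$m\geq3$ this is the same as a regular normal parabolic geometry of type
$(G,B)$~\cite[Theorem~3.1.14]{CS}. The cases $m=3$ and $m=4$ are the classical
geometries of second order equations under point transformations and third
order equations under contact transformations. When $m=6$, the distribution
$D^2$ descends to a $(2,3,5)$ distribution on the local leaf space of~$Y$, and
the integral curves of $X$ project to its abnormal curves. Every $(2,3,5)$
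distribution arises in this way~\cite[\S2]{IKTY}.

\begin{thm}\label{main}
A smooth machine is perfect at a regular point $x$ if and only if it is of
standard type near~$x$. In particular, perfect machines exist if and only if
$m\in\{2,3,4,6\}$.
\end{thm}

Before the proof, we make two comments on the statement.

\medskip{\bf Remarks.}\quad Regularity cannot be omitted. Consider
$X=\partial_u$ and $Y=\partial_v+(u^3/3+uv^2)\partial_w$ on~$\R^3$. The bracket
$(u^2+v^2)\partial_w$ vanishes at the origin. Even so, the integral of
$u^2+v^2$ over a rectangle is never zero and the machine is perfect.

Secondly, let $P$ and $L$ be $k$-dimensional manifolds, and let
$F\subset P\times L$ be a submanifold of dimension $k+1$ projecting
submersively to both. The fibres make $F$ into a machine. A circuit with an
even number of legs is a closed walk without backtracking in the bipartite
graph on $P\sqcup L$ whose edges are the points of~$F$. Therefore this graph
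has a cycle of length at most $2k$ unless $k\in\{1,2,3,5\}$. This applies to
the real `algebraically defined graphs' surveyed in~\cite{LW}, in every
dimension and with arbitrary smooth defining functions.

\medskip\noindent{\em Proof of necessity in Theorem~\ref{main}.}\enskip
Perfection and regularity are open conditions, so it suffices to identify the
symbol at~$x$. We work in $\n$ and label the controls so that, if just one of
$[X,[X,Y]]$ and $[Y,[Y,X]]$ is non-zero, then it is the first.

\smallskip{\bf Step 1}\enskip Sort the symbols into three classes. If all
brackets $[y_i,y_j]$ with $i+j=k-1$ vanish, then applying $\ad X$ gives
$[y_{i+1},y_j]=-[y_i,y_{j+1}]$. Hence the brackets with $i+j=k$ all agree, up
to sign, with the middle one, which is $[y_r,y_r]=0$ if $k=2r$ and
$[y_r,y_{r+1}]$ if $k=2r+1$. So one possibility is the following.
\begin{itemize}
\item[(i)] The $y_i$ commute and $\n$ has basis $X,y_0,\dots,y_{m-2}$.
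\end{itemize}
Otherwise, there is a least $l\geq0$ with $z\equiv[y_l,y_{l+1}]\not=0$, and
\begin{equation}\label{brackets}
[y_i,y_j]=\begin{cases}0&\mbox{if }i+j\leq2l\\
(-1)^{l-i}z&\mbox{if }i+j=2l+1.\end{cases}
\end{equation}
Then $y_{d-1}$ is a basis of $\n_d$ for $2\leq d\leq2l+2$, whilst $\n_{2l+3}$
is spanned by $y_{2l+2}$ and~$z$. There are two further possibilities.
\begin{itemize}
\item[(ii)] $y_{2l+2}=0$. Here $l\geq1$, by our labelling.
\item[(iii)] $y_{2l+2}\not=0$.
\end{itemize}
In case (ii), $z$ is central. Indeed, $[Y,z]=0$ by (\ref{brackets}) and the
Jacobi identity. If $w_i=[y_i,y_{2l+2-i}]$, then $w_0=w_{l+1}=0$ and
$w_i+w_{i+1}=(-1)^{l-i}[X,z]$. The alternating sum over $0\leq i\leq l$ gives
$(l+1)[X,z]=0$. So $\n$ has basis $X,y_0,\dots,y_{2l+1},z$ and $m=2l+4$.

The standard types are (i) with $m\leq4$ and (ii) with $l=1$. We must exclude
the rest.

\smallskip{\bf Step 2}\enskip Exclude (i) with $m\geq5$ and (ii) with $l\geq2$.
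Let $\h$ be the ideal spanned by the basis vectors other than~$X$, and put
$y(s)=\sum_i s^iy_i/i!$. The word
$$X(s_1)Y(c_1)X(s_2-s_1)Y(c_2)\cdots Y(c_k)X(s_{k+1}-s_k)$$
takes $1\in N$ to
\begin{equation}\label{product}
\exp(c_1y(s_1))\cdots\exp(c_ky(s_k))\exp(s_{k+1}X).
\end{equation}
It is enough to find a non-trivial word with $k\leq m-1$ at which
(\ref{product}) equals $1$ and is a submersion. For then the implicit function
theorem gives a nearby closed word for $(X_\epsilon,Y_\epsilon)$. It is still
non-trivial and has $2k+1<2m$ letters, contradicting perfection. We take
$s_{k+1}=0$. Varying $s_{k+1}$ supplies the direction~$X$, so it remains to
obtain~$\h$.

In case (i) we start from a parallelogram, as in the $8$-cycles of Wenger's
graphs~\cite{W}. Take $k=m-1$ and
$$(s_j)=(a,b,a,b,s_5,\dots,s_k),\qquad(c_j)=(1,1,-1,-1,0,\dots,0),$$
where $a,b,s_5,\dots,s_k$ are distinct. The word is non-trivial and the product
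is~$1$. The image of the derivative contains $y(a)$, $y'(a)$, $y(b)$, $y'(b)$,
and $y(s_5),\dots,y(s_k)$. These span~$\h$, since a non-zero polynomial of
degree at most $m-2$ cannot have $m-1$ zeroes.

In case (ii), $\h$ is a Heisenberg algebra and (\ref{brackets}) shows that
$[y(s),y(s')]$ is a non-zero constant multiple of $(s-s')^{2l+1}z$. Take
$k=2l+2$ and
$$\begin{array}{l}(s_j)=(a_1,a_2,a_3,a_1,a_2,a_3,s_7,\dots,s_k),\\[2pt]
(c_j)=(c_1,c_2,c_3,-c_1,-c_2,-c_3,0,\dots,0),\end{array}$$
where $a_1,a_2,a_3,s_7,\dots,s_k$ are distinct. Write
$[y(a_i),y(a_j)]=\omega_{ij}z$. The product is $\exp(Qz)$, where
$Q=\sum_{i<j}\omega_{ij}c_ic_j$ is a non-degenerate quadratic form. It vanishes
at $(c_1,c_2,c_3)=(\omega_{23},\omega_{13},-\omega_{12}/2)$, all of whose
entries are non-zero. Since $dQ\not=0$ there, the image of the derivative
contains~$z$. Modulo~$z$, it contains the $2l+2$ vectors $y(a_i)$, $y'(a_i)$,
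and $y(s_7),\dots,y(s_k)$, which span as before.

\smallskip{\bf Step 3}\enskip Exclude (iii). We shall find a cost that can
always be reduced by switching more often. This is the familiar chattering
approximation to a singular arc~\cite{AS}, and it will
contradict~(\ref{open}).

Choose a linear functional on $\n_{2l+3}$ that is non-zero on both $y_{2l+2}$
and~$z$. Divide $\n$ by its kernel and by all terms of higher degree. The
quotient has basis $X,y_0,\dots,y_{2l+1},z$ and in it $y_{2l+2}=\gamma z$ for
some $\gamma\not=0$. Multiplying $Y$ by a constant, we arrange that
$\gamma=(-1)^{l+1}$. On $\R^{l+3}$, with co\"ordinates
$(s,u_0,\dots,u_l,E)$, consider
$$\bar X=\frac\partial{\partial s}
+\sum_{j<l}u_{j+1}\frac\partial{\partial u_j}
-\frac\partial{\partial u_l}+u_0^2\frac\partial{\partial E},\qquad
\bar Y=\frac\partial{\partial u_l}.$$
For $0\leq i\leq l$ we find
$$\bar y_i=(-1)^i\frac\partial{\partial u_{l-i}}\quad\mbox{and}\quad
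\bar y_{l+1+i}=2(-1)^{l+1}u_i\frac\partial{\partial E},$$
whence $\bar z=-2\,\partial/\partial E$ and $\bar y_{2l+2}=(-1)^{l+1}\bar z$.
These complete vector fields satisfy the relations of the quotient and span
every tangent space. So $N$ acts on $\R^{l+3}$ and the orbit map of the origin
is a submersion. Pulling back by this map,
$$\Phi=E+(s-1)^2+u_l^2$$
is a function on $N$ without critical points.

Call a word {\em forward\/} if its times are non-negative. Suppose the times
spent on $X$ and $Y$ add up to $a$ and $b$, respectively. Starting from~$1$, we
arrive with $s=a$, with $u_l=b-a$, and with $E=\int_0^au_0^2\,ds$. There are
three consequences for forward words.
\begin{itemize}
\item If $\Phi<1$, then $a+b<5$.
\item Always $\Phi>0$. Otherwise $a=1$ and $u_0$ vanishes identically on an
$X$-leg, whereas $d^{l+1}u_0/ds^{l+1}=-1$ on such a leg.
\item The word $X(1/k)Y(1/k)\cdots$ with $2k$ letters has $\Phi\leq1/k^2$,
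since all the $|u_j|$ remain at most~$1/k$.
\end{itemize}
Let $e$ be the minimum of $\Phi$ over forward words with fewer than $m$ letters
and total time at most~$5$. By compactness $e>0$, and the empty word shows that
$e\leq1$. Choose $k$ with $1/k^2<e/2$. Let $K$ be the compact set of forward
words with $2k$ letters, starting with~$X$, of total time at most~$5$. Let
$\Phi_\epsilon:K\to\R$ be the value of $\Phi$ reached from $1$ by using
$(X_\epsilon,Y_\epsilon)$.

For small $\epsilon>0$ we have $|\Phi_\epsilon-\Phi_0|<e/4$ on~$K$. If $t\in K$
minimises~$\Phi_\epsilon$, it follows that $\Phi_0(t)<e$. Hence $t$ has total
time less than $5$ and reduces to an itinerary with at least $m$ legs. Each of
these legs contains a letter with positive time, so it may be lengthened or
shortened slightly without leaving~$K$. By (\ref{open}), the final point then
fills out a neighbourhood. Thus $\Phi$ has a local minimum on~$N$, which is
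impossible. \hfill$\square$

\section{The absence of short circuits}\label{pentagons}
Now let $\n$ be one of the four standard symbols. The left-invariant machine on
$N$ is perfect for a classical reason, which also applies over the complex
numbers. For $t\not=0$, the elements $\exp(tX)$ and $\exp(tY)$ lie in the
Bruhat cells of the two simple reflections. A circuit with $2j<2m$ legs would
equate two products of $j$ such elements, starting with different letters.
These products lie in different Bruhat cells, because the Weyl group is
dihedral of order~$2m$.

A curved machine of standard type is a small perturbation of this one. The
difficulty is that a short circuit might appear very close to a trivial word,
where the equations for a circuit are singular. We rule this out by showing
that the trivial words account for all the available multiplicity.

\begin{thm}\label{stable}
Let $(X_\epsilon,Y_\epsilon)$ be a smooth family of machines of standard type,
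defined near $\{0\}\times N\subset\R\times N$ and left-invariant when
$\epsilon=0$. Given bounded sets of starting points and times, there is no
circuit with fewer than $2m$ legs within these bounds when $\epsilon$ is
sufficiently small.
\end{thm}

Applying this to (\ref{rescale}) completes the proof of Theorem~\ref{main}.

\begin{proof}
Put $n=m-1$ and, for $t\in\R^{2n}$, let
$$\Psi_\epsilon(x,t)=x\cdot X_\epsilon(t_1)Y_\epsilon(t_2)\cdots
Y_\epsilon(t_{2n}).$$
After moving its starting point and padding with zeroes, a circuit with fewer
than $2m$ legs is a non-trivial solution of $\Psi_\epsilon(x,t)=x$.

\smallskip{\bf Step 1}\enskip Describe the trivial solutions. Take a plane tree
with $n$ edges, one of them marked, whose vertices are labelled alternately by
$X$ and~$Y$. A walk around the tree, starting at the $X$-end of the marked
edge, visits $2n$ corners. Assign the times $t_1,\dots,t_{2n}$ to these corners
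in order, and let $\tau_v$ be the sum of the times at the vertex~$v$. The $m$
equations $\tau_v=0$ define a subspace $T\subset\R^{2n}$ of dimension $n-1$.
Different marked trees give different subspaces, since $T$ determines which
corners share a vertex. Deleting a zero time and amalgamating its cyclic
neighbours corresponds to removing a leaf. By induction, the trivial words are
exactly the union of these subspaces, and likewise for complex times.

Choose a linear map $\pi:\R^{2n}\to\R^{n-1}$ that is an isomorphism on
every~$T$. In exponential co\"ordinates on~$N$, define
$$f(\epsilon,x,t)=(\epsilon,\,x,\,\Psi_\epsilon(x,t)-x,\,\pi(t)).$$
We shall count points in the fibres of $f$ with the multiplicities defined in
the appendix.

The components of $\Psi_0(1,t)$ are homogeneous polynomials whose degrees are
those of a graded basis of~$\n$. For $G_2$ they are $1,1,2,3,4,5$, and in all
four cases their product is~$n!$. By the Bruhat argument above, the complex
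zeroes of $\Psi_0(1,t)$ are the trivial words. So $(\Psi_0(1,t),\pi(t))$
vanishes only at $t=0$. By B\'ezout's Theorem and left-invariance, each fibre
$f^{-1}(0,x,0,b)$ has total multiplicity~$n!$, and it consists of trivial
words.

We claim that, {\em for every small~$\epsilon$, the trivial words in
$f^{-1}(\epsilon,x,0,b)$ have total multiplicity at least~$n!$}. This will
prove the theorem. For suppose we had non-trivial solutions
$(\epsilon_k,x_k,t^k)$ converging to $(0,x,t)$, and put $b=\pi(t)$. By
Theorem~\ref{multiplicity}(a), the finite set $f^{-1}(0,x,0,b)$ has a
neighbourhood in which every fibre of $f$ has total multiplicity at most~$n!$.
For large~$k$, this neighbourhood contains $(\epsilon_k,x_k,t^k)$ and all the
trivial words in the same fibre. Together these exceed~$n!$.

By Theorem~\ref{multiplicity}(a) again, it suffices to prove the claim for
generic~$b$, when the marked trees give distinct points of the fibre. From now
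on we fix $\epsilon$ and omit it.

\smallskip{\bf Step 2}\enskip Rewrite the equations near the point $p$ given by
a tree. The multiplicity at $p$ is that of $\Psi(x,t)-x$ on the slice where $x$
and $\pi(t)$ are fixed. The $\tau_v$ are co\"ordinates on this slice. Choose
any vertex $o$ as root and permute the word cyclically so that it ends at a
corner of~$o$. This conjugates the equations by a diffeomorphism. It leaves
unchanged the ideal they generate, but replaces $x$ by a point $x'$ varying
smoothly on the slice.

If a vertex has letter $Z$ and the branches above it have words
$B_1,\dots,B_k$, then
$$Z(r_0)B_1Z(r_1)\cdots B_kZ(r_k)
=\Big(\prod_{i=1}^kZ(s_i)B_iZ(-s_i)\Big)Z(r_0+\cdots+r_k),$$
where $s_i=r_0+\cdots+r_{i-1}$ and, at the root, $r_0=0$. Applying this at
every vertex, our equations become
\begin{equation}\label{factored}
x'\cdot\prod_vV_v(\tau_v)=x',
\end{equation}
with the factor for $o$ coming last. Here $V_v$ is the vector field obtained by
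transporting the letter of $v$ by the flows belonging to the successive
vertices on the path from $v$ to~$o$. It depends only on the partial
sums~$s_i$. The derivative of the equations at $p$ has the vectors $V_v(x')$ as
its columns. If these are dependent, then the multiplicity is at least~$2$.

For $m=2$ and $m=3$ there are one and two marked trees, as required. For $m=4$
there are five. One is the star with centre~$Y$. The flow of $Y$ preserves
$D^2$, which has rank~$3$ and so contains all four vectors~$V_v$. This star
therefore counts at least twice, giving a total of at least~$6$.

\smallskip{\bf Step 3}\enskip Estimate the multiplicities for~$G_2$. Here
$D^2,D^3,D^4$ have ranks $3,4,5$. From the symbol we see that
\begin{center}
the flow of $Y$ preserves $D^2$ and~$D^3$, and that of $X$ preserves~$D^4$.
\end{center}
Suppose every vertex is within distance two of an $X$-vertex~$o$. Then all six
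fields $V_v$ lie in $D^4$ and the multiplicity is at least~$2$.

Suppose instead that $o$ is a $Y$-vertex of valence $k\geq3$. The fields $V_v$
for its $k$ neighbours are sections of~$D^2$. On the local leaf space of~$Y$,
take privileged co\"ordinates for the $(2,3,5)$ distribution, centred at the
image of~$x'$. They have weights $1,1,2,3,3$. Pull them back to functions
$q_1,\dots,q_5$ and complete these to co\"ordinates centred at $x'$ by a
function~$q_0$. For all sections $V,V'$ of $D^2$ we then have, at~$x'$,
\begin{equation}\label{privileged}
Vq_3=Vq_4=Vq_5=0\quad\mbox{and}\quad VV'q_4=VV'q_5=0.
\end{equation}
In particular, $dq_4$ and $dq_5$ annihilate $D^3$ at~$x'$.

The equations (\ref{factored}) say that $q_0,\dots,q_5$ vanish at the left hand
side. The last factor $Y(\tau_o)$ has no effect on $q_1,\dots,q_5$. Give
weight $1$ to $\tau_v$ when $v$ is $o$ or a neighbour of~$o$, and weight $3$ to
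the other $5-k$ variables. Expand in the~$\tau_v$, with coefficients depending
on $x'$ and the~$s_i$. By (\ref{privileged}), the six equations have weighted
orders at least $1,1,1,2,3,3$. Theorem~\ref{multiplicity}(b) shows that the
multiplicity is at least $18/3^{5-k}$. This is $2$, $6$, or $18$, for $k=3$,
$4$, or~$5$.

There is an improvement when $k=3$ and the two remaining vertices $v,v'$ lie on
the same branch. Both are then within distance two of one $X$-neighbour of~$o$.
Hence $V_v$ and $V_{v'}$ lie in the same translate of $D^4$ by the flow of~$Y$.
This translate contains $D^3$ with codimension one, so at $p$ some non-trivial
combination of them lies in~$D^3$. Make a constant linear change of
$\tau_v,\tau_{v'}$ so that one new variable corresponds to this combination,
and give that variable weight~$2$. Its coefficients in the equations for $q_4$
and $q_5$ vanish at~$p$, so they have weighted order at least~$1$ on the slice.
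The orders of the six equations are therefore bounded as before and the
multiplicity is at least $18/6=3$.

\smallskip{\bf Step 4}\enskip Add up. A tree with five edges is a path, or the
tree ${\mathsf{H}}$ with two adjacent vertices of valence three, or else it has
a single centre from which three or more arms emanate. We name the last kind by
the lengths of their arms. Each labelled plane tree has five distinct markings
unless it is a star, since only a star has a symmetry of order five.
$$\begin{array}{l|c|c|c}
\mbox{tree}&\mbox{root}&\mbox{markings}&\mbox{multiplicity at least}\\ \hline
\mbox{path}&&5&1\\
(1,1,3)&X&5&1\\
(1,2,2)&X&5&2\\
(1,1,1,2)&X&5&2\\
(1,1,1,1,1)&X&1&2\\
(1,2,2)&Y&5&2\\
(1,1,3)&Y&5&3\\
{\mathsf{H}}&Y&5&3\\
(1,1,1,2)&Y&5&6\\
(1,1,1,1,1)&Y&1&18
\end{array}$$
The root is the centre or, for~${\mathsf{H}}$, its $Y$-vertex of valence three.
These $42$ marked trees contribute at least
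$$5\,(1+1+2+2+2+3+3+6)+2+18=120=5!$$
and the claim is proved.
\end{proof}

Theorem~\ref{stable} does not require the times to be small. We may therefore
allow arbitrary changes of direction in the following statement, where
consecutive sides of a polygon are understood to have different tangent lines.

\begin{thm}\label{five}
Every point of a five-manifold with a $(2,3,5)$ distribution has a
neighbourhood containing no closed polygon with five or fewer sides, all of
which are abnormal curves.
\end{thm}
\begin{proof}
Choose a frame $\xi_1,\xi_2$ for the distribution near the given point and let
$\sigma$ label the direction $\xi_1+\sigma\xi_2$. The associated machine is
$$Y=\partial_\sigma,\qquad X=\xi_1+\sigma\xi_2+e\,\partial_\sigma,$$
where the function $e$ is determined algebraically from the brackets of the
frame by the condition $y_4\in D^4$~\cite[\S2]{IKTY}. Dilate the five-manifold
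about the given point, leaving $\sigma$ alone. This gives a family as in
Theorem~\ref{stable}. Indeed, in the limit $\xi_1,\xi_2$ generate the free
three-step nilpotent algebra, $e=0$, and $X,Y$ generate~$\n$. So for each $R$
there is a neighbourhood containing no such polygon with $|\sigma|\leq R$
throughout. Now fix six different directions. A small polygon with at most five
sides stays a definite angle away from one of them. It remains to apply the
argument to six frames having $\xi_2$ in these directions.
\end{proof}

For example, two surfaces with different Gaussian curvatures, rolling without
slipping or twisting, define a $(2,3,5)$ distribution whose abnormal curves are
given by rolling along geodesics~\cite{BH}. By Theorem~\ref{five}, a small
geodesic polygon that restores their initial configuration must have at least
six sides. This holds whatever the surfaces. For two spheres whose radii are in
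the ratio $1:3$, the underlying incidence geometry is that of the classical
$G_2$ hexagon (cf.~\cite{BHu}).

\section{The curvature of a flying saucer}\label{saucer}
Let $C$ be a five-manifold with a $G_2$ contact structure, such as the
configuration space of a saucer equipped as in~\cite[\S4]{EN}. Let $F\to C$ be
the circle bundle whose fibres are the twisted cubics. The vertical line field
$X$ moves the joystick. An {\em autopilot\/} is a line field $Y$ on $F$ that
projects, at each point, onto the direction selected by the joystick. It
specifies what is meant by flying straight. The flat model has a preferred
autopilot, for which $F=G_2/B$ and $X,Y$ are tangent to the two fibrations.

\begin{thm}\label{flat}
The machine $(X,Y)$ is perfect everywhere if and only if the $G_2$ contact
structure is flat and $Y$ is the preferred autopilot.
\end{thm}
\begin{proof}
The flat model is of standard type and hence perfect. Conversely, choose an
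adapted co-frame $\omega^0,\dots,\omega^4$ as in the appendix of~\cite{EN},
with dual frame $X_0,\dots,X_4$. Thus
$$d\omega^0=\chi(\omega^1\wedge\omega^4-3\omega^2\wedge\omega^3),\qquad
d\omega^i=\sum_{1\leq j<k\leq4}a^i{}_{jk}\,\omega^j\wedge\omega^k
\bmod\omega^0,$$
and the cubic is $v(\sigma)=\sigma^3X_1+\sigma^2X_2+\sigma X_3+X_4$. We have
$X=\partial_\sigma$ and $Y=v+f\partial_\sigma$ for some function~$f$. Then
$D^2$ is spanned by $\partial_\sigma,v,v'$ and does not contain~$y_2$. If the
machine is perfect, Theorem~\ref{main} gives $[Y,y_1]\in D^2$ on a dense set
and hence everywhere. But, at $\sigma=0$ and modulo~$D^2$,
$$[Y,y_1]\equiv[X_4,X_3]+2fX_2\equiv a^1{}_{34}X_1+(a^2{}_{34}+2f)X_2.$$
So $f$ is determined there and $a^1{}_{34}=0$. In~\cite{EN} the harmonic
curvature is computed as a binary septic whose leading coefficient is
$\psi_0=a^1{}_{34}$. A constant change of adapted co-frame moves any point of
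the cubic to $\sigma=0$. Hence the autopilot is unique and the whole septic
vanishes. By \cite[Theorem~5]{EN}, the structure is flat.
\end{proof}

{\bf Remarks.}\quad In the language of cone structures, $[Y,y_1]\in D^2$ says
that $Y$ is a characteristic conic connection. Its relation to flatness is
known~\cite{HwN,IKTY}. What is new is that a pilot can test it. Near any point
where the septic is non-zero, and with any autopilot, some flight with at most
five straight stages brings the saucer back to its initial position and
attitude.

\section{Machines with more controls}\label{buildings}
Let $W$ be a Coxeter group with generators $s_1,\dots,s_r$, where $r\geq2$ and
each $s_is_j$ has finite order~$m_{ij}$. We say that pointwise independent line
fields $X_1,\dots,X_r$ on $F$ form a {\em local building of type $W$\/} if
their iterated brackets span $TF$ and the following hold.
\begin{itemize}
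\item For $i\not=j$, the fields $X_i$ and $X_j$ are tangent to a foliation with
leaves of dimension~$m_{ij}$.
\item For each reduced expression $s_{i_1}\cdots s_{i_k}$, a sufficiently small
itinerary $X_{i_1}(t_1)\cdots X_{i_k}(t_k)$, with non-zero times, is determined
by its endpoints.
\end{itemize}
The second condition is a local form of the uniqueness of minimal galleries of
given type. The flag manifold $G/B$ of a split semisimple group is a local
building, with $X_i$ tangent to its fibrations by circles. Tits~\cite{T2}
classified the thick irreducible spherical buildings of rank at least three,
and Burns and Spatzier~\cite{BS} related compact topological buildings to Lie
groups. The following needs only a germ.

\begin{thm}\label{tits}
If there is a local building of type~$W$, then $W$ is a finite Weyl group. Near
each point of an open dense set, the symbol is the nilradical of a Borel
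subalgebra in a split semisimple Lie algebra~$\g$, with the $X_i$ as simple
root vectors. If $W$ is irreducible and $r\geq3$, then near these points the
local building is isomorphic to an open subset of~$G/B$.
\end{thm}
\begin{proof}
By invariance of domain, every element of $W$ has length at most $\dim F$. So
$W$ is finite. We work on the open dense set where the bracket filtrations of
all the fields together, and of each pair, have locally constant rank. By
Theorem~\ref{moore}, each pair is perfect on its leaves. By Theorem~\ref{main},
$m_{ij}\in\{2,3,4,6\}$ and the symbol satisfies the Serre relations
$(\ad X_i)^{1-a_{ij}}X_j=0$ for a locally constant generalised Cartan matrix
$(a_{ij})$ with Weyl group~$W$. As $W$ is finite, this is the Cartan matrix of
a split semisimple algebra~$\g$. By Serre's Theorem, the symbol is a quotient
of the nilradical $\g_-$ of a Borel subalgebra. Thus
$$\dim F\leq\dim\g_-=\mbox{length of the longest element of }W\leq\dim F,$$
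and the symbol is~$\g_-$.

Now suppose $\g$ is simple and $r\geq3$. Write $\g=\g_-\oplus{\mathfrak{b}}$,
graded by height, with $f_\gamma\in\g_-$ a root vector for~$-\gamma$. Let
$\alpha_i$ be the simple roots, put $f_i=f_{\alpha_i}$, and let $\theta$ be the
highest root. We use three standard facts from~\cite{CS}.

Firstly, our line fields underlie a regular normal Cartan connection $\omega$
of type $(G,B)$, which is locally the model if its curvature $\kappa$ vanishes
\cite[Theorem~3.1.14 and Proposition~1.5.2]{CS}. Secondly, if $\kappa\not\equiv0$,
its lowest non-zero homogeneous component $\kappa_d$ has $d\geq1$ and is
harmonic \cite[Theorem~3.1.12]{CS}. Thirdly, by Kostant's Theorem
\cite[Theorem~3.3.5]{CS}, the harmonic $2$-cochains have a basis indexed by the
elements $w=s_is_j$ of length two. The cochain for $w$ sends
$f_i\wedge f_{s_i\alpha_j}$ to $f_{w\theta}$ and kills the other basis vectors
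of $\bigwedge^2\g_-$. Let $c_w$ be its coefficient in~$\kappa_d$.

Fix $i\not=j$ and let $\xi_i=\omega^{-1}(f_i)$. For any vector field $\zeta$ on
the Cartan bundle, with $u=\omega(\zeta)$,
\begin{equation}\label{structure}
\omega([\xi_i,\zeta])=[f_i,u]+\xi_iu-\kappa(f_i,u).
\end{equation}
Put $A_k=(\ad f_i)^kf_j$, which has degree $-k-1$. By (\ref{structure}) and
induction,
$$\omega((\ad\xi_i)^k\xi_j)=A_k+R_k+\mbox{terms of degree greater than }d-k-1,$$
where $R_k$ has degree $d-k-1$ and
$$R_0=0,\qquad R_{k+1}=[f_i,R_k]-\kappa_d(f_i,A_k).$$
Kostant's description shows that $\kappa_d(f_i,A_k)=0$ for $k<-a_{ij}$, whilst
for $k=-a_{ij}$ it is a non-zero constant times $c_wf_{w\theta}$. Since
$A_{1-a_{ij}}=0$, it follows that, wherever $c_w\not=0$, the term of lowest
degree in $\omega((\ad\xi_i)^{1-a_{ij}}\xi_j)$ is a non-zero multiple
of~$f_{w\theta}$.

On the other hand, the foliation tangent to $X_i$ and $X_j$ pulls back to a
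foliation of the Cartan bundle, tangent to $\xi_i$ and~$\xi_j$. At each point,
$\omega$ identifies its tangent space with a subspace
${\mathfrak{q}}\supset{\mathfrak{b}}$ of dimension
$\dim{\mathfrak{b}}+m_{ij}$. By (\ref{structure}), iterated brackets of $\xi_i$
and $\xi_j$ give elements of ${\mathfrak{q}}$ with lowest terms $f_\gamma$, for
each of the $m_{ij}$ positive roots $\gamma$ in the span of $\alpha_i$
and~$\alpha_j$. Counting dimensions, the lowest term of every element of
${\mathfrak{q}}$ lies in the span of these $f_\gamma$ and~${\mathfrak{b}}$. But
$\theta$ involves every simple root and $r\geq3$, so $w\theta$ involves a
simple root other than $\alpha_i$ and~$\alpha_j$. Hence $c_w=0$. As this holds
for every~$w$, we have $\kappa_d=0$, a contradiction. Therefore $\kappa=0$.
\end{proof}

\section*{Appendix: multiplicities of smooth maps}
Let $f$ be a smooth map between manifolds of the same dimension~$k$. Its {\em
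multiplicity\/} $\mu(p)$ at $p$ is the dimension of the algebra of formal power
series at~$p$, modulo the ideal generated by the components of $f-f(p)$. It is
$1$ if and only if $df_p$ is invertible. The following facts are standard
(cf.~\cite{AGV,GG}). We include proofs because we need them in the smooth
category.

\begin{thm}\label{multiplicity}
{\rm(a)} If $\mu(p)$ is finite, then $p$ has a neighbourhood $U$ in which the
multiplicities of the points of any one fibre of $f$ add up to at
most~$\mu(p)$.

{\rm(b)} Give local co\"ordinates at $p$ positive integer weights
$w_1,\dots,w_k$. If the components of $f-f(p)$ have weighted orders at least
$d_1,\dots,d_k$, then $\mu(p)\geq d_1\cdots d_k/w_1\cdots w_k$.
\end{thm}
\begin{proof}
For (a), let $g_1=1,g_2,\dots,g_\mu$ represent a basis of the local algebra. By
the Malgrange Preparation Theorem~\cite[Chapter~IV]{GG}, there are smooth
functions $c_{jab}$ such that
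$$\textstyle x_jg_a=\sum_b(c_{jab}\circ f)\,g_b$$
on a neighbourhood~$U$, where the $x_j$ are co\"ordinates. Take finitely many
points of $U$ in one fibre. Form the product of their local algebras, each
truncated by an arbitrary power of its maximal ideal. In this product, the span
of the $g_a$ contains $1$ and is preserved by multiplication by every~$x_j$. It
therefore contains all polynomials and, by interpolation, is the whole product.
So the product has dimension at most~$\mu$.

For (b), substitute $x_j=\sigma_j^{w_j}$. This multiplies the multiplicity by
$w_1\cdots w_k$ and gives components with ordinary orders at least
$d_1,\dots,d_k$. The multiplicity of such a map is at least $d_1\cdots d_k$ by
the local B\'ezout inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} A.A. Agrachev and Yu.L. Sachkov,
{\em Control Theory from the Geometric Viewpoint}, Springer 2004.

\bibitem{AGV} V.I. Arnold, S.M. Gusein-Zade, and A.N. Varchenko,
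{\em Singularities of Differentiable Maps, Volume I}, Birkh\"auser 1985.

\bibitem{BHu} J.C. Baez and J. Huerta,
{\em $G_2$ and the rolling ball},
Trans. Amer. Math. Soc. {\bf 366} (2014), 5257--5293.

\bibitem{B} A. Bella\"{\i}che,
{\em The tangent space in sub-Riemannian geometry},
Sub-Riemannian Geometry, Progr. Math. vol.~144, Birkh\"auser 1996, pp.~1--78.

\bibitem{BH} R.L. Bryant and L. Hsu,
{\em Rigidity of integral curves of rank 2 distributions},
Invent. Math. {\bf 114} (1993), 435--461.

\bibitem{BS} K. Burns and R. Spatzier,
{\em On topological Tits buildings and their classification},
Publ. Math. IH\'ES {\bf 65} (1987), 5--34.

\bibitem{CS} A. \v{C}ap and J. Slov\'ak,
{\em Parabolic Geometries I: Background and General Theory},
Amer. Math. Soc. 2009.

\bibitem{EN} M.G. Eastwood and P. Nurowski,
{\em Aerodynamics of flying saucers},
Commun. Math. Phys. {\bf 375} (2020), 2367--2387.

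\bibitem{FH} W. Feit and G. Higman,
{\em The nonexistence of certain generalized polygons},
J. Algebra {\bf 1} (1964), 114--131.

\bibitem{GG} M. Golubitsky and V. Guillemin,
{\em Stable Mappings and Their Singularities}, Springer 1973.

\bibitem{HiN} C.D. Hill and P. Nurowski,
{\em A car as parabolic geometry}, arXiv:1908.01169.

\bibitem{HwN} J.-M. Hwang and K. Neusser,
{\em Cone structures and parabolic geometries}, arXiv:2010.14958.

\bibitem{IKTY} G. Ishikawa, Y. Kitagawa, A. Tsuchida, and W. Yukuno,
{\em Duality of $(2,3,5)$-distributions and Lagrangian cone structures},
arXiv:1808.00149.

\bibitem{J} F. Jean,
{\em Control of Nonholonomic Systems: from Sub-Riemannian Geometry to Motion
Planning}, Springer 2014.

\bibitem{Kn} N. Knarr,
{\em The nonexistence of certain topological polygons},
Forum Math. {\bf 2} (1990), 603--612.

\bibitem{LW} F. Lazebnik and Y. Wang,
{\em Some families of graphs, hypergraphs and digraphs defined by systems of
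equations}, arXiv:2503.07915.

\bibitem{OSWW} G. Occhetta, L.E. Sol\'a Conde, K. Watanabe, and
J.A. Wi\'sniewski,
{\em Fano manifolds whose elementary contractions are smooth
${\mathbb{P}}^1$-fibrations: a geometric characterization of flag varieties},
Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 17} (2017), 573--607.

\bibitem{R} N. Rosehr,
{\em Compact generalized polygons and Moore graphs as stable graphs},
Innov. Incidence Geom. {\bf 11} (2010), 157--185.

\bibitem{T1} J. Tits,
{\em Sur la trialit\'e et certains groupes qui s'en d\'eduisent},
Publ. Math. IH\'ES {\bf 2} (1959), 13--60.

\bibitem{T2} J. Tits,
{\em Buildings of Spherical Type and Finite BN-Pairs},
Lecture Notes in Math. vol.~386, Springer 1974.

\bibitem{W} R. Wenger,
{\em Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s},
J. Combin. Theory Ser.~B {\bf 52} (1991), 113--116.
\end{thebibliography}
\end{document}
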